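\documentclass[11pt]{amsart}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage[a4paper, margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\mg}{\Mcal_g}
\newcommand{\rg}{\Rcal_g}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CH}{\mathrm{CH}}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\ram}{\mathrm{ram}}
\newcommand{\new}{\mathrm{new}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ol}{\overline}
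\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title{The first new cohomology classes on Prym moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\rg$ be the moduli space of \'etale double covers of curves of genus $g\ge4$. For every $d$ with $g/2\le d\le g-2$, we construct a higher Chow cycle in $\CH^d(\rg,1)$ whose class in $\H^{2d-1}(\rg,\QQ)$ is not pulled back from $\mg$. By theorems of Gaifullin and Borel, no such class exists in degree at most $g-2$. For even $g$, the cohomologies of $\rg$ and $\mg$ therefore first differ exactly in degree $g-1$, half the degree of the non--tautological bi--elliptic Prym cycle. We also show that the cohomology of $\rg$ modulo that of $\mg$ has dimension at least $e^{c\sqrt g}$ in degrees up to $(1+\epsilon)g$. The classes arise from a relation on the universal Prym variety, and are detected by an exact formula for Hodge integrals over the divisor of Wirtinger covers.
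\end{abstract}

\maketitle

\section{Introduction}

Since Mumford's work \cite{Mum}, a basic problem about moduli spaces of curves has been to find where the tautological classes stop accounting for everything. The Chow ring of $\mg$ is tautological for $g\le9$, see \cite{CL} and the references there, while the bi--elliptic locus in $\Mcal_{12}$ is not tautological \cite{vZ}.

\vskip 0.5em
Carasca and Redigolo \cite{CR} asked whether such phenomena occur earlier on the Prym moduli space $u:\rg\to\mg$. They proved that a component of the bi--elliptic locus of $\rg$ is non--tautological for all even $g\ge8$. Its class has cohomological degree $2g-2$.

\vskip 0.5em
The pullback $u^*$ is injective and its image contains the $\kappa$--classes. What is specific to Prym curves is thus measured by the \emph{new cohomology}
\[
\H^k_\new(\rg):=\H^k(\rg)/u^*\H^k(\mg).
\]
We use the same notation for other finite covers of $\mg$. The following is known about its vanishing.
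\begin{itemize}[label=--]
\item Putman \cite{Put} proved that $\H^k_\new(\rg)=0$ once $g$ exceeds a quadratic function of $k$.
\item Gaifullin \cite{Gai} proved that the rational cohomology of the Torelli group is an algebraic representation of $\Sp_{2g}(\ZZ)$ in degrees $k\le g-2$. Combined with Borel's theorem \cite{Bor,Tsh}, this gives $\H^k_\new(\rg)=0$ for $k\le g-2$.
\end{itemize}
For the compactified spaces in degrees at most $3$, see \cite{Fon}. We show that, for even $g$, new classes appear as soon as Gaifullin's range ends.

\begin{theorem}\label{thm: main}
Let $g\ge4$ and let $d$ be an integer with $g/2\le d\le g-2$. There is a higher Chow cycle $\zeta_d\in\CH^d(\rg,1)$ with non--zero class in $\H^{2d-1}_\new(\rg)$.
\end{theorem}

Multiplying these cycles by $\kappa$--classes gives many more.

\begin{theorem}\label{thm: growth}
For every $\epsilon>0$ there is $c>0$ such that, for all sufficiently large $g$,
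\[
\sum_{k\le(1+\epsilon)g}\dim\H^k_\new(\rg)\ \ge\ e^{c\sqrt g}.
\]
\end{theorem}

For comparison, the whole tautological ring of $\mg$ has dimension $e^{O(\sqrt g)}$, since it is spanned by monomials of degree at most $3g-3$ in the $\kappa$--classes. Theorem \ref{thm: main} determines the optimal stable range in even genus.

\begin{corollary}\label{cor: range}
Let $g\ge4$. The smallest $k$ with $\H^k_\new(\rg)\ne0$ is $g-1$ if $g$ is even, and is $g-1$ or $g$ if $g$ is odd. The same holds for the moduli space of curves with full level $\ell$ structure for every even $\ell$, and for at least one of the two moduli spaces $\mathcal S_g^\pm$ of spin curves.
\end{corollary}

The vanishing half of Corollary \ref{cor: range} is the consequence of \cite{Gai,Bor,Tsh} just mentioned; our contribution is the non--vanishing. We do not decide degree $g-1$ for odd $g$. Our classes have odd degree, so they also leave open the first codimension in which $\rg$ has a new ordinary algebraic cycle.

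\vskip 0.5em
The idea is to compare two reasons for the vanishing of one class. The Prym variety has dimension $g-1$, so its polarisation satisfies $\theta^g=0$. This gives a relation $P_d=0$ among the $\kappa$--classes of $\rg$ whenever $2d\ge g$. The same relation then holds on $\mg$. Each of the two vanishings expresses $P_d$ as a boundary class, and the difference of the two expressions is the boundary of $\zeta_d$. The Prym expression has no term on the divisor $\Delta_0^\ram$ of covers ramified at a node, and has a term $\rho_d$ on the divisor $\Delta_0''$ of Wirtinger covers. A class from $\mg$ has proportional residues along these two divisors, so it suffices to prove that $\rho_d\ne0$. This is the main computation of the paper.

\vskip 0.5em
The relation $P_d$ is a Prym version of those obtained by Morita \cite{Mor} from symplectic invariant theory and by Randal-Williams \cite{RW} from the universal Jacobian. On the interior, our evaluation of graphs is an analogue of the contraction formula of Kawazumi and Morita \cite{KM}.

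\subsection{Structure of the paper}
In Section \ref{sec: prelim} we construct the relation together with its boundary term $\rho_d$. In Section \ref{sec: rho} we compute the Hodge integrals of $\rho_d$ against all polynomials in the $\kappa$--classes. The main results are deduced in Section \ref{sec: proofs}.

\subsection{Notation}
We work with stacks over $\mathbb C$ and with rational coefficients. Chow groups and higher Chow groups of quotient stacks are those of \cite{EG}.
\begin{itemize}
\item $h:=g-1$.
\item $\Ccal\to\Mcal_{h,2}$: The universal curve, with sections $p,q$ and cotangent classes $\psi_p,\psi_q$.
\item $K$, $\pi$: The relative canonical class of a family of curves, and the projection to the base from any of its fibre powers.
\item $\kappa_i$: The Arbarello--Cornalba classes \cite{AC}. On $\Mcal_{h,2}$ we have $\pi_*K^{i+1}=\kappa_i-\psi_p^i-\psi_q^i$ and $\kappa_0=2h$.
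\item $\{\sum_{i\ge0} c_iz^i\}:=\sum_{i\ge0} c_i\kappa_i$.
\item $[s^n]A$: The coefficient of $s^n$ in $A$. We put $(-1)!!=1$.
\end{itemize}

\section{Preliminaries}\label{sec: prelim}

In this section $g\ge2$ is arbitrary.

\subsection{A partial compactification of \texorpdfstring{$\rg$}{Rg}}

Let $\mg^\circ=\mg\cup\Delta_0$ be the stack of irreducible stable curves with at most one node. Inside the stack of admissible double covers, consider the smooth open substack
\[
U=\rg\cup\Delta_0''\cup\Delta_0^\ram .
\]
Here $\Delta_0''$ and $\Delta_0^\ram$ parametrise, respectively, the Wirtinger covers of curves in $\Delta_0$ and the covers ramified at the node. They are disjoint smooth divisors, each proper and surjective over $\Delta_0$. The flat map $u:U\to\mg^\circ$ satisfies
\begin{equation}\label{eq: ramification}
u^*\Delta_0=\Delta_0''+2\Delta_0^\ram .
\end{equation}
We refer to \cite{Bea,ACV,FL} for these facts. Let $X\to U$ be the universal covering curve and $\iota$ its involution. The total space $X$ is smooth, and $\pi_*K^{i+1}=2\kappa_i$, where $\kappa_i$ is pulled back from $\mg^\circ$. The fibres over $\Delta_0^\ram$ are irreducible.

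\vskip 0.5em
Write $i:\Delta_0''\hookrightarrow U$ for the inclusion. The gluing map $\chi:\Mcal_{h,2}\to\Delta_0''$ is finite and \'etale. The pullback of $X$ consists of two copies $\Ccal^+,\Ccal^-$ of $\Ccal$, exchanged by $\iota$, with $p^\pm$ glued to $q^\mp$. Under $\chi$, the class $\kappa_i$ pulls back to $\kappa_i$, and $[\Delta_0'']$ pulls back to $-\psi_p-\psi_q$.

\vskip 0.5em
On both boundary divisors, $\iota$ acts trivially on the first homology of the dual graph. The Prym varieties therefore form an abelian scheme $\Pcal\to U$ of relative dimension $g-1$, see \cite{Bea}.

\subsection{The Abel--Prym class}

On the fibre power $\Ccal^n$ we define divisor classes $D_{ij}=D_{ji}$ for $i,j\in\{1,\dots,n,p,q\}$. For $i\ne j$, this is the locus where the two points coincide; in particular $D_{pq}=0$. We put $D_{ii}=-K_i$ for $1\le i\le n$, and $D_{pp}=-\psi_p$, $D_{qq}=-\psi_q$. For $1\le i,j\le n$, set
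\begin{equation}\label{eq: varpi}
\varpi_{ij}=D_{ij}-\tfrac12(D_{ip}+D_{iq}+D_{jp}+D_{jq})-\tfrac14(\psi_p+\psi_q).
\end{equation}
On $X^2=X\times_UX$, let $D^+$ be the diagonal and $D^-$ the graph of $\iota$. The preimage of $\Delta_0''$ has two components $V^+$ and $V^-$, on which the two points lie on the same component and on opposite components of the curve.

\begin{lemma}\label{lem: Pi}
There is a class $\Pi\in\mathrm{Pic}(X^2)\otimes\QQ$, symmetric in the two factors and anti--invariant under $\iota$ in each, whose pullbacks $\Pi_{ij}$ to $X^n$ have the following properties.
\begin{enumerate}[label=$\roman*)$]
\item $\Pi\cap[X^2]=D^+-D^-+\frac14(V^+-V^-)$.
\item $\Pi_{ii}=-K_i+\frac14[\Delta_0'']$.
\item For signs $e_1,\dots,e_n$, the restriction of $\Pi_{ij}$ to $\Ccal^{e_1}\times\dots\times\Ccal^{e_n}$ is $e_ie_j\varpi_{ij}$.
\item $\bigl(\sum_{i,j}t_it_j\Pi_{ij}\bigr)^g\cap[X^n]=0$, as a polynomial in $t_1,\dots,t_n$.
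\end{enumerate}
\end{lemma}

\begin{proof}
Over $\rg$ we have the Abel--Prym map $x\mapsto\mathcal O(2x-2\iota x)$. Since $X$ is smooth and $\Pcal$ is an abelian scheme, it extends to $\alpha:X\to\Pcal$ by \cite[\S8.4]{BLR}, and $\alpha\circ\iota=-\alpha$. Let $\theta$ be the symmetric class of the polarisation, trivialised along the zero section, and let $\mathrm{add}$ be the group law. Define
\[
\Pi=(\alpha\times\alpha)^*(\mathrm{add}^*\theta-\mathrm{pr}_1^*\theta-\mathrm{pr}_2^*\theta).
\]
Over $\rg$ this is a non--zero multiple of the Deligne pairing of $x-\iota x$ with $y-\iota y$, whose class is $2(D^+-D^-)$. We rescale $\theta$ so that $\Pi=D^+-D^-$ over $\rg$.

\vskip 0.5em
The difference $\Pi\cap[X^2]-(D^+-D^-)$ is anti--invariant and is supported over the boundary. The divisor over $\Delta_0^\ram$ is invariant, so the difference equals $c(V^+-V^-)$ for some $c\in\QQ$. Take a Wirtinger fibre $C^+\cup C^-$ and a general point $x\in C^+$. On the curve $\{x\}\times C^+$, the classes $\Pi,D^+,D^-,V^+,V^-$ have degrees $0,1,0,-2,2$. Hence $c=1/4$, which is $i)$.

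\vskip 0.5em
The stack $X^2$ is smooth away from pairs of nodes. These have codimension two in the diagonal $X$ and in $\Ccal^+\times\Ccal^+$, so we may discard them when restricting $i)$. This gives $ii)$. On $\Ccal^+\times\Ccal^+$, the divisors $D^+$, $D^-$, $V^-$ and $V^++V^-$ restrict to
\[
D_{12},\qquad 0,\qquad D_{1p}+D_{1q}+D_{2p}+D_{2q},\qquad -\psi_p-\psi_q .
\]
Together with anti--invariance, this gives $iii)$.

\vskip 0.5em
For integers $t_i$, the pullback of $2\theta$ under $(x_i)\mapsto\sum t_i\alpha(x_i)$ is $\sum t_it_j\Pi_{ij}$. Since $\Pcal$ has relative dimension $g-1$, we have $\theta^g=0$ in $\CH^g(\Pcal)$ by \cite{DM}. This proves $iv)$.
\end{proof}

\subsection{Graphs and the Prym relation}

\begin{definition}
Let $\Gamma$ be a graph on the vertices $1,\dots,n$, with loops and multiple edges allowed. We set
\[
I(\Gamma)=2^{-n}\pi_*\Bigl(\prod_{ij\in E(\Gamma)}\Pi_{ij}\cap[X^n]\Bigr)\in\CH^\bullet(U),\qquad
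J(\Gamma)=\pi_*\prod_{ij\in E(\Gamma)}\varpi_{ij}\in\CH^\bullet(\Mcal_{h,2}).
\]
We let $\kappa(\Gamma)$ be the product, over the connected components of $\Gamma$, of $(-1)^b\kappa_{b-1}$, where $b$ is the first Betti number of the component.
\end{definition}

By a \emph{universal polynomial} we mean an element of $\QQ[\kappa_0,\kappa_1,\dots,\psi_p,\psi_q]$ which does not depend on $h$. The rule $D_{ij}D_{jk}=D_{ij}D_{ik}$ shows that $J(\Gamma)$ is given by such a polynomial. In any fixed degree, the classes $\kappa_1,\kappa_2,\dots,\psi_p,\psi_q$ satisfy no relation in $\H^\bullet(\Mcal_{h,2})$ for $h\gg0$, see \cite{Loo}. Consequently, an identity between universal polynomials which holds for every $h$ is an identity of polynomials.

\begin{lemma}\label{lem: contraction}
Suppose that all vertices of $\Gamma$ have even valence. Then $I(\Gamma)=\kappa(\Gamma)-i_*r(\Gamma)$ for a class $r(\Gamma)\in\CH^\bullet(\Delta_0'')$ such that $\chi^*r(\Gamma)$ is a universal polynomial $\rho(\Gamma)$. As polynomials,
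\[
J(\Gamma)=\kappa(\Gamma)+(\psi_p+\psi_q)\rho(\Gamma).
\]
\end{lemma}

\begin{proof}
If all edges are loops, the first assertion follows from Lemma \ref{lem: Pi} $ii)$. Otherwise, apply Lemma \ref{lem: Pi} $i)$ to an edge $e$ which is not a loop. The term $D^+$ contributes $\frac12I(\Gamma/e)$. So does $-D^-$, by anti--invariance, because an odd number of other half--edges meet each endpoint of $e$. The last term contributes $\frac14i_*r'$ for a class $r'$ on $\Delta_0''$. By Lemma \ref{lem: Pi} $iii)$, each of the $2^n$ components $\Ccal^{e_1}\times\dots\times\Ccal^{e_n}$ contributes $2^{-n}J(\Gamma\setminus e)$ to $\chi^*r'$, since the signs cancel at each vertex. Hence $\chi^*r'=J(\Gamma\setminus e)$. The graph $\Gamma/e$ again has even valences, and the first assertion follows by induction.

\vskip 0.5em
The same sign computation gives $\chi^*i^*I(\Gamma)=J(\Gamma)$. Pulling back the first assertion, we obtain the second for every $h$, and hence as an identity of polynomials.
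\end{proof}

Take $d$ vertices with four labelled half--edges each. Every perfect matching of the $4d$ half--edges defines a graph $\Gamma$. Let
\[
P_d,\quad F_d,\quad r_d,\quad \rho_d
\]
be the sums of $\kappa(\Gamma)$, $J(\Gamma)$, $r(\Gamma)$, $\rho(\Gamma)$ over all matchings, multiplied by $(-1)^d/d!$. The first two have degree $d$ and the last two have degree $d-1$.

\begin{proposition}\label{prop: relation}
We have $\chi^*r_d=\rho_d$ and $F_d=P_d+(\psi_p+\psi_q)\rho_d$. If $2d\ge g$, then
\[
P_d=i_*r_d\quad\text{in }\CH^d(U).
\]
\end{proposition}

\begin{proof}
If $2d\ge g$, then $(\sum t_it_j\Pi_{ij})^{2d}$ vanishes on $X^d$ by Lemma \ref{lem: Pi} $iv)$. Its coefficient of $t_1^4\cdots t_d^4$ pushes forward to a positive multiple of $\sum_\Gamma I(\Gamma)$. Now apply Lemma \ref{lem: contraction}.
\end{proof}

\section{The Class \texorpdfstring{$\rho_d$}{rho} in the Cohomology of \texorpdfstring{$\Mcal_{g-1,2}$}{M(g-1,2)}}\label{sec: rho}

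From now on $g/2\le d\le g-2$, and we put $M=g-2-d$. Note that
\begin{equation}\label{eq: degrees}
d-M-2=2d-g\ge0 .
\end{equation}

\subsection{Hodge integrals}

For a polynomial $B$ of degree $h-2$ in the $\kappa$-- and $\psi$--classes, set
\[
\langle B\rangle=\int_{\ol\Mcal_{h,2}}B\,\psi_p\psi_q\lambda_h\lambda_{h-1}.
\]
The class $\lambda_h\lambda_{h-1}$ vanishes on every boundary divisor except the one where $p$ and $q$ lie on a rational tail, and $\psi_p$ vanishes on that one. The kernel of $\H^\bullet(\ol\Mcal_{h,2})\to\H^\bullet(\Mcal_{h,2})$ is spanned by pushforwards from the normalised boundary divisors. Hence
\begin{equation}\label{eq: detect}
\langle B\rangle\ne0\quad\Longrightarrow\quad B\ne0\text{ in }\H^\bullet(\Mcal_{h,2}).
\end{equation}
We use the formula conjectured by Faber, see \cite{GP,BS}: if all $k_i\ge1$ and $\sum k_i=h-2+n$, then
\begin{equation}\label{eq: faber}
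\int_{\ol\Mcal_{h,n}}\psi_1^{k_1}\cdots\psi_n^{k_n}\lambda_h\lambda_{h-1}=b_h\,\frac{(2h+n-3)!}{\prod(2k_i-1)!!},\qquad b_h=\frac{|B_{2h}|}{2^{2h-1}(2h)!}.
\end{equation}

\begin{notation}
Give the variable $T_m$ degree $1$ and weight $m$. Define a linear map $\Theta$ from $\QQ[T_0,T_1,\dots]$ to polynomials in the $\kappa$--classes by
\[
\Theta(T_{m_1}\cdots T_{m_k})=\sum_{\sigma\in\mathfrak S_k}\ \prod_{\text{cycles $c$ of }\sigma}\kappa_{\sum_{i\in c}m_i}.
\]
This is the pushforward of $\prod_i\psi_{2+i}^{m_i+1}$ from $\ol\Mcal_{h,2+k}$, see \cite{AC}. Define polynomials
\[
I_m(v)=\frac1{m!}\int_{-1/2}^{1/2}\Bigl(\frac14-x^2\Bigr)^m(4x^2-v)^m\,dx .
\]
Thus $I_0=1$, the leading term of $I_m$ is $(-v/2)^m/(2m+1)!!$, and $I_m>0$ on $\mathbb R$ if $m$ is even. For $f\in\QQ[T_0,T_1,\dots]$ we write $f(I)=f(I_0,I_1,\dots)\in\QQ[v]$ and
\[
\mu(f)=\int_0^1(1-v)(1+v)^{2d-g}f(I)\,dv .
\]
\end{notation}

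The rest of this section proves the following formula.

\begin{theorem}\label{thm: integral}
If $f$ is homogeneous of degree $k$ and of weight $M$, then
\[
\langle\rho_d\,\Theta(f)\rangle=-2^{g-3}\bigl(2^{g-1}-(-1)^M\bigr)\,(2h+k-1)!\,b_h\cdot\mu(f).
\]
\end{theorem}

\begin{example}
Let $g=4$ and $d=2$. Summing over the $105$ matchings gives
\[
P_2=\tfrac92\kappa_1^2-48\kappa_2,\qquad \rho_2=-21\kappa_1+\tfrac{105}2(\psi_p+\psi_q).
\]
The first is the known relation $3\kappa_1^2=32\kappa_2$ on $\Mcal_4$. By \eqref{eq: faber}, $\langle\rho_2\rangle=(-42+35)\,5!\,b_3$. This agrees with Theorem \ref{thm: integral}, since $\mu(1)=1/2$.
\end{example}

\subsection{A generating series}

All series below are formal power series in $t$. Let
\[
W_a(x)=\tfrac12x^2-tx^4+ax ,
\]
and let $L_0(a)$ be the value of $W_a$ at its critical point $x=-a+O(t)$. Define $x(s,a)=s-a+O(t)$ in $\QQ[s,a][[t]]$ by
\begin{equation}\label{eq: morse}
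W_a(x(s,a))=L_0(a)+\tfrac12s^2 .
\end{equation}
We write $x'=\partial x/\partial s$ and put
\[
\Phi_i(z)=\sum_{l\ge0}(2l-1)!!\,z^l\,[s^{2l}]\bigl((x+a)^ix'\bigr),\qquad\Phi=\Phi_0 .
\]

\begin{lemma}\label{lem: series}
The series $F=\sum_{n\ge0}F_nt^n$ is given by
\[
F=\sum_{n\ge0}\frac1{n!}\,\partial_a^n\Big|_{a=0}\Bigl(e^{-\{\log\Phi\}}\,2^{-n}\sum_{i+j=n}\binom ni\Phi_i(\psi_p)\Phi_j(\psi_q)\Bigr).
\]
\end{lemma}

\begin{proof}
Let $\xi_1,\dots,\xi_m,\xi_p,\xi_q$ be formal Gaussian variables with covariances $D_{ij}$. This means that the expectation $\mathbf E$ of a monomial is the sum, over the perfect matchings of its factors, of the products of the covariances. Put $\bar\xi=(\xi_p+\xi_q)/2$. By \eqref{eq: varpi}, the variables $\xi_l-\bar\xi$ have covariances $\varpi_{ij}$. Taylor's formula gives
\[
(-1)^mm!\,F_m=\pi_*\mathbf E\prod_{l=1}^m(\xi_l-\bar\xi)^4=\sum_n\frac1{n!}\,\partial_a^n\Big|_{a=0}\pi_*\mathbf E\Bigl(\bar\xi^{\,n}\prod_{l=1}^m(\xi_l-a)^4\Bigr).
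\]
Expand the last expectation as a sum over graphs on the vertices $1,\dots,m,p,q$. A connected component with first Betti number $b$ contributes $\pi_*(-K)^b$ if it contains neither $p$ nor $q$. It contributes $(-\psi_p)^b$ or $(-\psi_q)^b$ if it contains just one of them, and $0$ if it contains both.

\vskip 0.5em
The same graphs are counted by a single Gaussian variable $\xi$ of variance $z$. Put $Z_i=\mathbf E\bigl(\xi^ie^{t(\xi-a)^4/z}\bigr)$. By the exponential formula, $\log Z_0$ counts connected graphs with weight $z^{b-1}$, while $Z_i/Z_0$ counts connected graphs having one additional $i$--valent vertex with weight $z^b$. The formal substitution $\xi=x(s,a)+a$ in the Gaussian integral gives
\[
Z_i=e^{-(L_0(a)+a^2/2)/z}\,\Phi_i(z).
\]
The $z^{-1}$ term of $\log Z_0$ does not contribute, as $\pi_*1=0$. After multiplying classes of degree $l$ by $(-1)^l$, the series $\sum_m\frac{t^m}{m!}\pi_*\mathbf E\bigl(\xi_p^i\xi_q^j\prod_l(\xi_l-a)^4\bigr)$ therefore becomes
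\[
\exp\Bigl(-\sum_{l\ge0}\pi_*K^{l+1}\cdot[z^l]\log\Phi\Bigr)\frac{\Phi_i(\psi_p)}{\Phi(\psi_p)}\frac{\Phi_j(\psi_q)}{\Phi(\psi_q)}=e^{-\{\log\Phi\}}\Phi_i(\psi_p)\Phi_j(\psi_q).
\]
Since $F_m$ has degree $m$, this change of signs also removes the factor $(-1)^m$.
\end{proof}

Fix $f$ as in Theorem \ref{thm: integral}. Put $x_\pm=x(\pm s,a)$, $y=x_+-x_-$ and $L=L_0(a)+s^2/2$, and define
\[
A_m=\frac1{m!\,y}\int_{x_-}^{x_+}(L-W_a(x))^m\,dx,\qquad G(s,a)=y^{-2h}f(A_0,A_1,\dots).
\]
The series $G$ is even in $a$. Let $a(s)=s+O(ts^3)$ be the solution of $x(s,a(s))=0$.

\begin{lemma}\label{lem: residue}
We have $t^d\langle\rho_d\,\Theta(f)\rangle=2^{2h-1}(2h+k-1)!\,b_h\cdot R$, where
\[
R=\Res_{s=0}\Bigl(G(s,0)\log\frac{x(s,0)\,a(s)}{s^2}+\int_0^{a(s)}\bigl(G(s,a)-G(s,0)\bigr)\frac{da}a\Bigr)s\,ds .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: Integrating the $\kappa$--classes.} By \eqref{eq: faber}, there are linear forms $N_n$ on polynomials $B$ in the $\kappa$--classes such that, for $i,j\ge1$,
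\[
\int_{\ol\Mcal_{h,2}}B\,\Theta(f)\,\psi_p^i\psi_q^j\lambda_h\lambda_{h-1}=\frac{N_{i+j}(B)}{(2i-1)!!\,(2j-1)!!}.
\]
For $\phi=\sum\phi_lz^l$, put $\widehat\phi=\sum\phi_ls^{2l}/(2l+1)!!$. If $\phi_0=1$, then $e^{-\{\log\phi\}}=\Theta\bigl(\exp(-\sum_{l\ge1}\phi_lT_l)\bigr)$. Formula \eqref{eq: faber} and the binomial series then give
\[
\int_{\ol\Mcal_{h,2}}e^{-\{\log\phi\}}\psi_p^i\psi_q^j\lambda_h\lambda_{h-1}=\frac{(2h-1)!\,b_h}{(2i-1)!!\,(2j-1)!!}\,[s^{2h-2i-2j}]\,\widehat\phi^{\,-2h}.
\]
As $\kappa_0=2h$, this remains true when $\phi_0\ne1$. Apply it to $\phi=\Phi\cdot(1-\sum_{l=1}^k\eta_lz^{m_l})$, with new variables $\eta_l$, and extract the coefficient of $\eta_1\cdots\eta_k$. On the left this inserts $\Theta(T_{m_1}\cdots T_{m_k})$. On the right we use $\widehat{z^m\Phi}=yA_m/2s$, which follows from \eqref{eq: morse} and
\[
\frac1{m!}\int_{-s}^s\Bigl(\frac{s^2-\sigma^2}2\Bigr)^m\sigma^{2l}\,d\sigma=\frac{2\,(2l-1)!!}{(2l+2m+1)!!}\,s^{2l+2m+1}.
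\]
With $C=4^h(2h+k-1)!\,b_h$, the result is
\begin{equation}\label{eq: Nn}
N_n\bigl(e^{-\{\log\Phi\}}\bigr)=C\,[s^0]\,s^{2n}G(s,a).
\end{equation}

\vskip 0.5em
\emph{Step 2: Dividing by $\psi_p+\psi_q$.} Define a linear form $\Lambda$ by $\Lambda(B)=0$ and
\[
\Lambda(B\psi_p^i\psi_q^j)=\frac{N_{i+j+1}(B)}{2(i+j)\,(2i-1)!!\,(2j-1)!!}\qquad(i+j\ge1).
\]
Since $(2i+1)+(2j+1)=2(i+j+1)$, we have $\Lambda\bigl((\psi_p+\psi_q)B\psi_p^i\psi_q^j\bigr)=\langle B\psi_p^i\psi_q^j\,\Theta(f)\rangle$. Moreover, $\Lambda$ vanishes outside degree $d$. Proposition \ref{prop: relation} gives $t^d\langle\rho_d\,\Theta(f)\rangle=\Lambda(F)$.

\vskip 0.5em
Replacing $z^l$ by $\sigma^{2l}/(2l-1)!!$ turns $\Phi_i(z)$ into the even part of $(x(\sigma,a)+a)^ix'(\sigma,a)$. By Lemma \ref{lem: series} and \eqref{eq: Nn},
\begin{equation}\label{eq: LambdaF}
\Lambda(F)=C\Res_{s=0}\Bigl(\int_0^s\bigl(H(\sigma)-H(0)\bigr)\frac{d\sigma}\sigma\Bigr)s\,ds,
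\end{equation}
where
\[
H(\sigma)=\frac14\sum_{\sigma_1,\sigma_2=\pm\sigma}\ \sum_{n\ge0}\frac1{n!}\,\partial_a^n\Big|_{a=0}\Bigl(G(s,a)\,x'(\sigma_1,a)\,x'(\sigma_2,a)\,(a+Y)^n\Bigr)
\]
and $Y=\frac12\bigl(x(\sigma_1,a)+x(\sigma_2,a)\bigr)$.

\vskip 0.5em
\emph{Step 3: Summing over $n$.} Modulo $t$, the series $a+Y$ does not depend on $a$. The sum over $n$ is therefore finite for each power of $t$, and Lagrange inversion applies. It identifies the sum with the value of $G\,x'(\sigma_1,a)x'(\sigma_2,a)/(-\partial_aY)$ at the solution $a$ of $Y=0$.

\vskip 0.5em
If $\sigma_1=-\sigma_2$, the solution is $a=0$. Differentiating \eqref{eq: morse} gives $\partial_ax=-xx'/\sigma$ there. If $\sigma_1=\sigma_2=\sigma$, the solution is $a=a(\sigma)$, where $x'=\sigma/a(\sigma)$ and $\partial_ax=-x'/a'(\sigma)$. The case $\sigma_1=\sigma_2=-\sigma$ contributes the same amount by symmetry. Thus
\[
H(\sigma)=\frac12\,G(s,0)\,\frac{\sigma x'(\sigma,0)}{x(\sigma,0)}+\frac12\,G(s,a(\sigma))\,\frac{\sigma a'(\sigma)}{a(\sigma)} .
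\]
Substituting this into \eqref{eq: LambdaF} gives $\Lambda(F)=\frac12CR$.
\end{proof}

\subsection{Evaluating the residue}

We need one elementary identity.

\begin{lemma}\label{lem: circle}
Let $\alpha=(1-\delta)/2$ and $\beta=(1+\delta)/2$, with $0\le\delta\le1$. Then
\[
\frac1{m!}\int_{-\beta}^{\alpha}(x^2-\alpha^2)^m(x^2-\beta^2)^m\,dx=I_m(\delta^2).
\]
\end{lemma}

\begin{proof}
On the circle $x^2+\bar x^2=\alpha^2+\beta^2$ in the real $(x,\bar x)$--plane, the integrand is $S^m$, where $S=\alpha^2\beta^2-x^2\bar x^2$. Integrate along an arc from $(-\beta,-\alpha)$ to $(\alpha,\beta)$. The reflection $(x,\bar x)\mapsto(-\bar x,-x)$ preserves $S$ and reverses the arc. Hence $\int S^mdx=\int S^md\bar x=\int S^mdw$, where $w=(x+\bar x)/2$ runs from $-1/2$ to $1/2$. Finally, $S=(\frac14-w^2)(4w^2-\delta^2)$ on the circle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: integral}]
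We pass from $(s,a)$ to the coordinates $(y,\delta)$ defined by
\[
x_+=\tfrac12y(1-\delta),\qquad x_-=-\tfrac12y(1+\delta),
\]
and put $\tau=ty^2$. Modulo $t$ we have $y=2s$ and $\delta=a/s$. The curves $a=0$ and $a=a(s)$ become $\delta=0$ and $\delta=1$. The equation $W_a(x_+)=W_a(x_-)$ gives
\begin{equation}\label{eq: a}
a=\tfrac12y\delta\bigl(1-\tau(1+\delta^2)\bigr).
\end{equation}
We can write $L-W_a(x)=(x_+-x)(x-x_-)(\frac12-tq_2)$, where $q_2$ is a quadratic form in $x,x_+,x_-$. Since $h-M=d+1$, it follows that
\[
G=y^{-2d-2}Q(\tau,\delta),\qquad -W_a'(x_+)W_a'(x_-)=y^2N(\tau,\delta),
\]
where $Q$ and $N$ are polynomials of degrees at most $M$ and $2$ in $\tau$. Differentiating $W_a(x_\pm)=L$ gives $W_a'(x_+)W_a'(x_-)\,dx_+\wedge dx_-=y\,dL\wedge da$. Also, $dL\wedge da=s\,ds\wedge da$ and $dx_+\wedge dx_-=-\frac y2\,dy\wedge d\delta$. Hence
\begin{equation}\label{eq: form}
G\,s\,ds\wedge\frac{da}a=y^{-2d}\,\frac{N\,Q}{\delta\bigl(1-\tau(1+\delta^2)\bigr)}\,\frac{dy}y\wedge d\delta .
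\end{equation}
Let $a=a_\varepsilon(s)$ be the curve $\delta=\varepsilon$. Coefficientwise in $t$,
\begin{equation}\label{eq: cutoff}
R=\lim_{\varepsilon\to0}\ \Res_{s=0}\Bigl(\int_{a_\varepsilon(s)}^{a(s)}G\,\frac{da}a+G(s,0)\log\frac{x(s,0)\,a_\varepsilon(s)}{s^2}\Bigr)s\,ds .
\end{equation}

\vskip 0.5em
\emph{The integral term.} Use $\delta\in[\varepsilon,1]$ as the variable of integration and take the residue first. For fixed $\delta$, it can be computed in the coordinate $y$ by means of \eqref{eq: form}. By \eqref{eq: degrees}, the polynomial $NQ$ has degree at most $d$ in $\tau$. With $\tau_0=1/(1+\delta^2)$, we therefore have
\[
[\tau^d]\,\frac{NQ}{1-\tau/\tau_0}=\tau_0^{-d}\,N(\tau_0,\delta)\,Q(\tau_0,\delta).
\]
To evaluate $N$ and $Q$, set $y=1$ and $t=\tau_0$. Then $a=0$ by \eqref{eq: a}, so $L-W_a(x)=\tau_0(x^2-x_+^2)(x^2-x_-^2)$. Using Lemma \ref{lem: circle}, we find
\[
N(\tau_0,\delta)=-\tau_0^2\,\delta^2(1-\delta^2),\qquad Q(\tau_0,\delta)=\tau_0^M\,f(I)\big|_{v=\delta^2}.
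\]
The integral term thus tends to
\[
-t^d\int_0^1\delta(1-\delta^2)(1+\delta^2)^{2d-g}\,f(I)\big|_{v=\delta^2}\,d\delta=-\tfrac12\,t^d\mu(f).
\]

\vskip 0.5em
\emph{The logarithmic term.} Along $\delta=0$ we have
\[
x(s,0)=\frac y2,\qquad s^2=\frac{y^2}4\Bigl(1-\frac\tau2\Bigr),\qquad s\,ds=\frac{y^2}4(1-\tau)\frac{dy}y .
\]
By \eqref{eq: a}, the logarithm in \eqref{eq: cutoff} is $\log\varepsilon+\log\frac{1-\tau}{1-\tau/2}+O(\varepsilon)$. The polynomial $(1-\tau)Q(\tau,0)$ has degree less than $d$, so $\log\varepsilon$ does not contribute. For $n\ge1$ we have $[\tau^n]\log\frac{1-\tau}{1-\tau/2}=-\int_1^2\tau^{-n-1}d\tau$. The logarithmic term therefore tends to
\[
\frac{t^d}4\int_1^2(\tau-1)\,Q(\tau,0)\,\tau^{-d-1}\,d\tau .
\]
Substitute $\tau=2/(1+v)$. For $y=1$ and $\delta=0$ we have $L-W_0(x)=-\frac\tau4(\frac14-x^2)(4x^2-v)$, so $Q(\tau,0)=(-\tau/4)^Mf(I)$. The last integral then equals $(-1)^M2^{-g}t^d\mu(f)$.

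\vskip 0.5em
Altogether, $R=-2^{-g}\bigl(2^{g-1}-(-1)^M\bigr)t^d\mu(f)$. The theorem follows from Lemma \ref{lem: residue}.
\end{proof}

\section{Proof of the Main Theorems}\label{sec: proofs}

\subsection{A key lemma}

\begin{lemma}\label{lem: key}
There is $\zeta_d\in\CH^d(\rg,1)$ with the following property. If $B$ is a homogeneous polynomial in the $\kappa$--classes and $\rho_dB\ne0$ in $\H^\bullet(\Mcal_{h,2})$, then the class of $\zeta_dB$ is non--zero in $\H^\bullet_\new(\rg)$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop: relation}, $P_d$ vanishes in $\CH^d(\rg)$, and hence in $\CH^d(\mg)$. On $\mg^\circ$ it is therefore the pushforward of some $\gamma\in\CH^{d-1}(\Delta_0)$. By \eqref{eq: ramification} and Proposition \ref{prop: relation}, the element
\[
(u^*\gamma-r_d,\ 2u^*\gamma)\in\CH^{d-1}(\Delta_0'')\oplus\CH^{d-1}(\Delta_0^\ram)
\]
pushes forward to $P_d-P_d=0$ in $\CH^d(U)$. By the localisation sequence \cite{Blo,EG}, it is the boundary of some $\zeta_d\in\CH^d(\rg,1)$. The cycle class map takes boundaries to residues, so the class of $\zeta_dB$ has residues $(u^*(\gamma B)-r_dB,\ 2u^*(\gamma B))$.

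\vskip 0.5em
Suppose that this class is the pullback of a class on $\mg$ with residue $\gamma'\in\H^\bullet(\Delta_0)$. By \eqref{eq: ramification}, its residues are then $(u^*\gamma',2u^*\gamma')$. Pullback from $\Delta_0$ to $\Delta_0^\ram$ is injective, so the second components give $\gamma'=\gamma B$. The first components now give $r_dB=0$ in $\H^\bullet(\Delta_0'')$. Applying $\chi^*$, we get $\rho_dB=0$.
\end{proof}

\subsection{The first new classes}

\begin{proof}[Proof of Theorem \ref{thm: main}]
We have $\Theta(T_M)=\kappa_M$. By Lemma \ref{lem: key}, \eqref{eq: detect} and Theorem \ref{thm: integral}, it is enough to show that $\mu(T_M)\ne0$. If $M$ is even, then $I_M>0$ and so $\mu(T_M)>0$.

\vskip 0.5em
Let $M$ be odd. After substituting $w=4x^2$ in $I_M$, we see that $\mu(T_M)$ is a positive multiple of
\[
\int_0^1\!\!\int_0^1(1-v)(1-w)(w-v)^M\,\omega(v,w)\,dv\,dw,\qquad \omega(v,w)=\frac{(1+v)^{2d-g}(1-w)^{M-1}}{\sqrt w}.
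\]
The function $\omega$ is non--decreasing in $v$ and strictly decreasing in $w$. Hence $\omega(v,w)<\omega(w,v)$ for $v<w$. The rest of the integrand is antisymmetric, and is positive for $v<w$. The integral is therefore negative.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: range}]
Each cover in the statement corresponds to the preimage, in the mapping class group $\mathrm{Mod}_g$, of a finite index subgroup $\Gamma\subset\Sp_{2g}(\ZZ)$. Its new cohomology is $\H^\bullet(\mathrm{Mod}_g,E)$, where $E=\QQ[\Sp_{2g}(\ZZ)/\Gamma]/\QQ$.

\vskip 0.5em
Let $\mathcal I_g$ be the Torelli group. For $j\le g-2$, the space $\H^j(\mathcal I_g)$ is a finite--dimensional algebraic representation of $\Sp_{2g}(\ZZ)$ by \cite{Gai}. For such a representation $V$ and $i\le g-1$, the groups $\H^i(\Gamma,V)$ do not depend on $\Gamma$, by \cite{Bor} and \cite[Theorem 2]{Tsh}. Equivalently, $\H^i(\Sp_{2g}(\ZZ),V\otimes E)=0$. The Hochschild--Serre spectral sequence gives $\H^k(\mathrm{Mod}_g,E)=0$ for $k\le g-2$.

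\vskip 0.5em
Theorem \ref{thm: main} with $d=\lceil g/2\rceil$ gives a new class on $\rg$, of degree $g-1$ for even $g$ and of degree $g$ for odd $g$. For even $\ell$, the level $\ell$ space covers $\rg$, and pullback is injective. Finally, identify theta characteristics with quadratic forms $\vartheta$ on $\mathbb F_2^{2g}$ refining the intersection pairing. The map $\vartheta\mapsto\sum_\eta(-1)^{\vartheta(\eta)}[\eta]$ is an isomorphism between the permutation representations of $\Sp_{2g}(\ZZ)$ on these forms and on $\mathbb F_2^{2g}$. Hence
\[
\H^k_\new(\mathcal S_g^+)\oplus\H^k_\new(\mathcal S_g^-)\cong\H^k_\new(\rg).\qedhere
\]
\end{proof}

\subsection{Products with \texorpdfstring{$\kappa$}{kappa}--classes}

\begin{proposition}\label{prop: free}
Suppose that $M$ is even, and let $n\ge4$ satisfy $6n^2\le M$. There is a set $A\subset\{1,\dots,n\}$ with $n-3$ elements such that the classes
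\[
\zeta_d\,\kappa_{a_1}\cdots\kappa_{a_r},\qquad 0\le r\le n,\quad a_1\le\dots\le a_r\text{ in }A,
\]
are linearly independent in $\H^\bullet_\new(\rg)$.
\end{proposition}

\begin{proof}
Consider the commuting derivations $\partial_a=\sum_mT_{m+a}\,\partial/\partial T_m$. The definition of $\Theta$ gives
\begin{equation}\label{eq: multiplication}
\kappa_a\,\Theta(f)=\Theta(T_af-\partial_af).
\end{equation}
We will test against polynomials which vanish to high order along the curve $v\mapsto(I_m(v))_m$, so that only the derivations in \eqref{eq: multiplication} contribute.

\vskip 0.5em
Regard $I_m$ as a binary form of degree $m$. The forms $I_1$ and $I_2$ have no common zero, because $I_1$ has a real root and $I_2>0$ on $\mathbb R$. The ring of binary forms is thus finite of rank two over $\QQ[I_1,I_2]$. For $3\le b\le n$, take the minimal polynomial of $I_b$ over this subring, and use $T_0$ to make it homogeneous for the degree. We obtain $E_b\in\QQ[T_0,T_1,T_2,T_b]$, homogeneous for degree and weight, of weight at most $2b$, such that
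\[
E_b(I)=0,\qquad(\partial E_b/\partial T_b)(I)\ne0 .
\]
Over $\QQ(v)$, the differentials of $E_3,\dots,E_n$ at $I$ therefore cut out a $3$--dimensional subspace of $\QQ(v)^{n+1}$.

\vskip 0.5em
The vectors $(I_a,\dots,I_{a+n})$ for $1\le a\le n$ are linearly independent over $\QQ(v)$. Indeed, the leading coefficient of $\det(I_{a+i})_{1\le a\le n,\,0\le i<n}$ is a non--zero multiple of $\det\bigl(1/(2a+2i+1)!!\bigr)$. After multiplying row $a$ by $(2a+2n-1)!!$, the columns become polynomials in $a$ of degrees $n-1,\dots,0$, so this determinant is non--zero. It follows that the matrix $\bigl((\partial_aE_b)(I)\bigr)$ has rank at least $n-3$. Choose $A$ with $n-3$ elements so that the vectors $\bigl((\partial_aE_b)(I)\bigr)_b$, $a\in A$, are independent.

\vskip 0.5em
Let $B\ne0$ be a polynomial in the $\kappa_a$, $a\in A$, which is homogeneous of codimension $j$ and has polynomial degree $r\le n$. Let $B_r$ be its part of polynomial degree $r$. Symmetric powers of an injective linear map are injective. Hence there are $b_1,\dots,b_r$ such that
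\[
f_1:=B_r(-\partial)\,(E_{b_1}\cdots E_{b_r})\qquad\text{satisfies}\qquad f_1(I)\ne0 .
\]
The polynomial $f_1$ is homogeneous for degree and weight. Its weight $w$ satisfies $w\le j+2nr\le3n^2$, so $m=M-2w$ is even and non--negative. Put $f=T_mf_1E_{b_1}\cdots E_{b_r}$. By \eqref{eq: multiplication},
\[
B\,\Theta(f)=\Theta(T_mf_1^2+f_2),
\]
where $f_2$ has weight $M$ and lies in the ideal generated by the $E_b$. Indeed, a term lies in this ideal unless each of the $r$ factors $E_{b_i}$ is differentiated. Every homogeneous component of $f_2$ vanishes at $I$. By Theorem \ref{thm: integral}, $\langle\rho_dB\,\Theta(f)\rangle$ is then a non--zero multiple of $\mu(T_mf_1^2)$, which is positive. We conclude by \eqref{eq: detect} and Lemma \ref{lem: key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: growth}]
We may assume that $\epsilon\le1/5$. Choose $d\in\{\lceil g/2\rceil,\lceil g/2\rceil+1\}$ so that $M$ is even, and put $n=\lfloor\sqrt{\epsilon g/3}\rfloor$. For large $g$ we have $6n^2\le M$. Proposition \ref{prop: free} provides $\binom{2n-3}{n}\ge2^n$ independent new classes, of degrees at most $2d-1+2n^2\le(1+\epsilon)g$.
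\end{proof}

\end{document}
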